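# The sharp Bonnet–Myers theorem for Kähler manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a compact Kähler manifold of complex dimension $n\ge2$ with $\operatorname{Ric}\ge2(n+1)g$ has diameter strictly less than $2\arctan\sqrt n$. The constant is optimal in every dimension: it is approached by volume-collapsing toric metrics on $\mathbb{CP}^n$. This disproves the conjecture that $(\mathbb{CP}^1)^n$ has the largest diameter. We also show that almost maximal diameter forces almost equality in the Kähler estimate for the first eigenvalue.

## 1. Introduction

Throughout, $(M,g,J)$ is a compact connected Kähler manifold of complex dimension $n\ge2$. We write $\Delta=\operatorname{div}\nabla$, and $\lambda_1$ is the first positive eigenvalue of $-\Delta$.

A positive lower Ricci bound controls the volume (Bishop), the first eigenvalue (Lichnerowicz) and the diameter (Myers). None of these Riemannian estimates is sharp for Kähler manifolds. The sharp Kähler forms of the first two are known.

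* **Volume.** The maximum is attained by $\mathbb{CP}^n$. This is due to Fujita [9] in the Einstein case and to Zhang [19] in general. Li–Miao–Zhang [12] found the sharp gap below the maximum.
* **First eigenvalue.** If $\operatorname{Ric}\ge g$, then $\lambda_1\ge2$ [10, Theorem 2.4.5]. Chu–Wang–Zhang [7] proved the optimal rigidity theorem for this bound, and H. Wang [18] proved their almost rigidity conjecture.

A sharp diameter bound is known under a lower bound on the bisectional curvature [13, 8]. Under a Ricci bound alone the problem has remained open.

For $\operatorname{Ric}\ge g$, Myers' bound is $\pi\sqrt{2n-1}$. Liu [14] showed that it can be lowered by a dimensional constant. Baudoin–Munteanu [2] improved it by the factors $1-\frac1{24n}$ and $1-\frac1{200\sqrt n\log n}$, the latter using an idea of J. Wang. Chakraborty–Wang–Wu [4] sharpened the first factor to $1-\frac1{4n}+O(n^{-2})$. They conjectured that the optimal bound is $\pi\sqrt n$, the diameter of $(\mathbb{CP}^1)^n$ [4, Conjecture 1.4].

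We determine the optimal bound. We use the normalization
$$\operatorname{Ric}\ge2(n+1)g,\tag{1.1}$$
in which the Fubini–Study metric has diameter $\pi/2$ and the eigenvalue estimate reads $\lambda_1\ge4(n+1)$.

**Theorem A.** *If (1.1) holds, then*
$$\operatorname{diam}(M,g)<2\arctan\sqrt n .$$

**Theorem B.** *For every $n\ge2$ there is a sequence of smooth torus-invariant Kähler metrics on $\mathbb{CP}^n$ satisfying (1.1) whose diameters tend to $2\arctan\sqrt n$. Their volumes tend to zero.*

**Theorem C.** *For every $\varepsilon>0$ there is $\delta=\delta(n,\varepsilon)>0$ such that (1.1) and $\operatorname{diam}(M,g)\ge2\arctan\sqrt n-\delta$ imply*
$$4(n+1)\le\lambda_1\le4(n+1)+\varepsilon .$$

Thus, for $\operatorname{Ric}\ge g$, the supremum of the diameter is
$$L_n=2\sqrt{2n+2}\,\arctan\sqrt n=\pi\sqrt{2n}-2\sqrt2+O(n^{-1/2}),$$
and it is never attained.

| $n$ | conjectured $\pi\sqrt n$ | optimal $L_n$ | Myers $\pi\sqrt{2n-1}$ |
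|---|---|---|---|
| 2 | 4.443 | 4.680 | 5.441 |
| 3 | 5.441 | 5.924 | 7.025 |
| 4 | 6.283 | 7.002 | 8.312 |

For $n\ge5$ we have $2\sqrt2\arctan\sqrt n>\pi$. Hence $L_n>\pi\sqrt n$, and the conjecture fails, in every dimension $n\ge2$. The Sobolev inequality of [4, Conjecture 1.3] fails too, since it implies the bound $\pi\sqrt n$, as explained there.

**The meaning of the constant.** Put
$$r_0=\arctan\sqrt n,\qquad F_0(r)=(n+1)\cos^2r-1 .$$
Then $F_0$ is the radial first eigenfunction of the Fubini–Study metric, and $r_0$ is its zero. The extremal model is the double of the Fubini–Study ball of radius $r_0$. This double is not a Kähler manifold, because the Levi form of the distance spheres jumps across the seam. Collapsing Kähler metrics can nevertheless reproduce its radial geometry. This picture was suggested by the Calabi–Yau degenerations of Sun–Zhang [16].

**Method.** We solve $\Delta u=h(\rho)|\nabla u|$, where $\rho$ is a truncated distance function. Hirsch–Kazaras–Khuri–Zhang [11] used equations of this type to reprove the theorems of Myers and Cheng. We then combine the two Bochner formulas available on a Kähler manifold, as in [15, 14, 2]. The new point is that the relative weight of the two formulas varies with $\rho$. It solves a Riccati equation and vanishes at $\rho=r_0$, and this choice gives the exact identity (3.5).

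Sections 2–4 prove Theorems A and C. Section 5 proves Theorem B and can be read independently.

## 2. The weights

**Lemma 2.1.** *The solution of*
$$y'=\Psi(r,y):=(1+3y)\tan r-(1-y)\big(n+(n-1)y\big)\cot r,\qquad y(r_0)=0,$$
*exists on $(0,r_0]$. It satisfies $y'(r_0)=0$, $\;0<y<1$ on $(0,r_0)$, and*
$$(y')^2\le4n\,y\csc^2r.\tag{2.1}$$

*Proof.* For $0\le y\le1$ and $0<r\le r_0$,
$$\Psi_r=\csc^2r\,\big[(1+3y)\tan^2r+(1-y)(n+(n-1)y)\big]>0,$$
$$\Psi_y=3\tan r+(1+2(n-1)y)\cot r>0 .$$
Since $\tan^2r_0=n$, we have $y'(r_0)=0$ and $y''(r_0)=\Psi_r>0$. So $0<y<1$ and $y'<0$ immediately to the left of $r_0$. Let $(r_1,r_0)$ be the maximal interval on which these inequalities hold.

Suppose $r_1>0$. The solution extends past $r_1$, with $0<y(r_1)\le1$ and $y'(r_1)\le0$. The value $y(r_1)=1$ is impossible, because $\Psi(r_1,1)>0$. If $y'(r_1)=0$, then $y''(r_1)=\Psi_r>0$, so $y'>0$ just to the right of $r_1$, which is also impossible. This contradicts maximality, so $r_1=0$.

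The inequality $y'\le0$ gives
$$(1+3y)\tan^2r\le(1-y)(n+(n-1)y)\le n.$$
Hence $y''=\Psi_r+\Psi_yy'\le2n\csc^2r$. As $\csc^2$ is decreasing,
$$\tfrac12y'(r)^2=\int_r^{r_0}y''\,|y'|\le2n\,y(r)\csc^2r.\qquad\square$$

On $(0,r_0]$ define
$$c=\cot r,\qquad k=\cot r-\tan r,\qquad R=k+(n-1)(1+y)c,$$
$$x=k-\tfrac14R,\qquad h=2x+2(n-1)c,\qquad N=\big(n+(n-1)y\big)\csc^2r+\sec^2r .$$

**Lemma 2.2.** *These functions satisfy*
$$R'+y'\big(x-\tfrac12h\big)=-N,\tag{2.2}$$
$$R+4y(x-c)=-y',\tag{2.3}$$
$$-\tfrac18R^2+2y\big(x^2+(n-1)c^2\big)-\tfrac{1+y}2h^2+R(h+x)+2(n+1)=N.\tag{2.4}$$

*Proof.* We have $R=(n+(n-1)y)\cot r-\tan r$. Thus $R'=(n-1)cy'-N$, which is (2.2).

The differential equation says $y'=4y\tan r-(1-y)R$. Since $x-c=-\tan r-R/4$, this is (2.3).

For (2.4), put $z=(n-1)c$, so that $h=2(x+z)$ and $(1+y)z=R-k$. The left side of (2.4), minus $2y(n-1)c^2+2(n+1)$, equals
$$\begin{aligned}
-\tfrac18R^2-2x^2-(4x+2z)(R-k)+R(3x+2z)
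&=2x^2-\tfrac18R^2+2kz\\
&=2k^2-kR+2kz\\
&=k^2+(1-y)kz .
\end{aligned}$$
Now substitute $k^2=\cot^2r+\tan^2r-2$ and $kz=(n-1)(\cot^2r-1)$. $\square$

At $r_0$ we have $y=y'=R=h=0$. Using the reflection $r\mapsto2r_0-r$, extend $y,N$ to $(r_0,2r_0)$ as even functions and $R,h,x,c$ as odd functions. Then $y,R,h$ are $C^1$ on $(0,2r_0)$. The functions $x,c$ jump at $r_0$. They keep their original values there and will never be differentiated.

The identities (2.2)–(2.4) hold on all of $(0,2r_0)$. By (2.1), and since $N>n\csc^2r$ on $(0,r_0]$, there is a continuous function $\kappa:(0,2r_0)\to(0,1)$ with
$$|y'|\le2\kappa\sqrt{yN}.\tag{2.5}$$
Finally, $R(r)\to+\infty$ as $r\to0$.

## 3. The integral inequality and the diameter bound

Assume (1.1). Let $p\ne q$ be points of $M$, and write $d_p=d(p,\cdot)$. Take $\epsilon>0$ smaller than both the injectivity radius and $d(p,q)/2$, and put
$$\Omega=M\setminus\big(B_\epsilon(p)\cup B_\epsilon(q)\big).$$
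For small $\eta>0$, call a Lipschitz function $\rho:\Omega\to[\eta,2r_0-\eta]$ *admissible* if $\rho=\eta$ on $\partial B_\epsilon(p)$ and $\rho=2r_0-\eta$ on $\partial B_\epsilon(q)$. On $\Omega$, the functions of Section 2 and their derivatives are always evaluated at $\rho$.

### The equation

For admissible $\rho$, consider
$$\Delta u=h|\nabla u|\ \text{ in }\Omega,\qquad u=0\text{ on }\partial B_\epsilon(p),\qquad u=1\text{ on }\partial B_\epsilon(q).\tag{3.1}$$
This problem has a solution. Indeed, with $h$ replaced by $th$ for $t\in[0,1]$, any solution satisfies a linear equation with bounded drift, so $0\le u\le1$. The $W^{2,s}$ estimate and interpolation bound $u$ in $W^{2,s}$, uniformly in $t$, for each $s<\infty$. The Leray–Schauder theorem in $C^1(\Omega)$ then applies.

The right side of (3.1) lies in $W^{1,s}$, so $u\in W^{3,s}(\Omega)$ for all $s<\infty$. In particular, $u$ is $C^2$ up to the boundary. By Hopf's lemma, $\nabla u\neq0$ on $\partial\Omega$.

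### The divergence identity

Write
$$v=\nabla u,\qquad S=\nabla^2u,\qquad S^\pm=\tfrac12\big(S\pm S(J\cdot,J\cdot)\big).$$
We identify symmetric tensors with endomorphisms. The tensors $S^+$ and $S^-$ are orthogonal, and $\operatorname{tr}S^+=\Delta u$.

The Kähler identity $\nabla_ku_{i\bar j}=\nabla_iu_{k\bar j}$ gives $\operatorname{div}S^+=\frac12d\Delta u$. Together with the usual Bochner formula, this yields
$$\begin{aligned}
\operatorname{div}(S^+v)&=|S^+|^2+\tfrac12\langle\nabla\Delta u,v\rangle,\\
\operatorname{div}(S^-v)&=|S^-|^2+\tfrac12\langle\nabla\Delta u,v\rangle+\operatorname{Ric}(v,v).
\end{aligned}\tag{3.2}$$

Define a vector field of class $W^{1,s}$ by
$$Z=S^-v+y\,S^+v-\tfrac{1+y}2(\Delta u)\,v+R\,|v|\,v.\tag{3.3}$$
Where $v\neq0$, put $\nu=v/|v|$ and $\Pi^\pm=\nu\otimes\nu\pm J\nu\otimes J\nu$, and define
$$E=S^-+\tfrac14R|v|\,\Pi^-,\qquad D=S^+-|v|\big(x\,\Pi^++c\,(g-\Pi^+)\big),\qquad W=|v|\nabla\rho-v .$$
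Where $v=0$, set $\nu,E,D,W$ equal to zero. The tensor $D$ commutes with $J$, and it is trace-free by (3.1).

**Lemma 3.1.** *Almost everywhere in $\Omega$,*
$$\operatorname{div}Z\ge Q+\tfrac N2\big(1-|\nabla\rho|^2\big)|v|^2,\tag{3.4}$$
*where*
$$Q=|E|^2+(1-\kappa)\big(y|D|^2+\tfrac N2|W|^2\big)\ge0 .$$

*Proof.* By (3.2), the third derivatives cancel in $\operatorname{div}Z$:
$$\begin{aligned}
\operatorname{div}Z={}&|S^-|^2+y|S^+|^2-\tfrac{1+y}2(\Delta u)^2+\operatorname{Ric}(v,v)+R|v|\big(\Delta u+S(\nu,\nu)\big)\\
&+\Big\langle\nabla\rho,\ y'\big(S^+v-\tfrac12(\Delta u)v\big)+R'|v|v\Big\rangle .
\end{aligned}$$
Almost everywhere on $\{v=0\}$ we have $S=0$, so both sides of (3.4) vanish there.

Where $v\ne0$, we have $S^+\nu=D\nu+xv$ and
$$|S^-|^2+R|v|S^-(\nu,\nu)=|E|^2-\tfrac18R^2|v|^2,$$
$$|S^+|^2=|D|^2+4(x-c)|v|D(\nu,\nu)+2\big(x^2+(n-1)c^2\big)|v|^2 .$$
Substitute these formulas and $\Delta u=h|v|$. By (2.3) and (2.4), the first line of $\operatorname{div}Z$ becomes
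$$|E|^2+y|D|^2-y'|v|D(\nu,\nu)+N|v|^2+\operatorname{Ric}(v,v)-2(n+1)|v|^2 .$$
By (2.2), the second line is $|v|\langle\nabla\rho,\ y'D\nu-Nv\rangle$. Adding the two gives the exact identity
$$\begin{aligned}
\operatorname{div}Z={}&|E|^2+y|D|^2+y'\langle D\nu,W\rangle+\tfrac N2|W|^2\\
&+\tfrac N2\big(1-|\nabla\rho|^2\big)|v|^2+\big(\operatorname{Ric}-2(n+1)g\big)(v,v).
\end{aligned}\tag{3.5}$$
Since $D$ commutes with $J$, we have $|D|^2\ge2|D\nu|^2$. So (2.5) gives
$$|y'\langle D\nu,W\rangle|\le\kappa\big(y|D|^2+\tfrac N2|W|^2\big).$$
Together with (1.1), this proves (3.4). $\square$

**Proposition 3.2.** *There is $\eta_0>0$, depending on $\Omega$, such that for $\eta\le\eta_0$ and every admissible $\rho$,*
$$\int_\Omega Q<\int_\Omega\tfrac N2\big(|\nabla\rho|^2-1\big)|v|^2.\tag{3.6}$$

*Proof.* On $\partial\Omega$ the vector $\nu$ is a unit normal. It points into $\Omega$ along $\partial B_\epsilon(p)$ and out of $\Omega$ along $\partial B_\epsilon(q)$. For tangent vectors $X$ we have $S(X,X)=|v|\,\mathrm{II}(X,X)$, where $\mathrm{II}=\nabla\nu$ is the second fundamental form. The terms containing $S(\nu,\nu)$ cancel in $\langle Z,\nu\rangle$, leaving
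$$\langle Z,\nu\rangle=|v|^2\Big(R-\tfrac{1+y}2\operatorname{tr}\mathrm{II}-\tfrac{1-y}2\,\mathrm{II}(J\nu,J\nu)\Big).$$
The last two terms in parentheses are bounded independently of $\eta$. The first equals $R(\eta)$ on $\partial B_\epsilon(p)$ and $-R(\eta)$ on $\partial B_\epsilon(q)$. Since $R(\eta)\to+\infty$, the outward flux of $Z$ is strictly negative for small $\eta$. Now integrate (3.4). $\square$

**Corollary 3.3.** *If (1.1) holds, then $\operatorname{diam}M\le2r_0$.*

*Proof.* Otherwise choose $p,q,\epsilon$ with $d(p,q)\ge2r_0+2\epsilon$. The function
$$\rho=\min\{d_p-\epsilon+\eta,\ 2r_0-\eta\}$$
is admissible and has $|\nabla\rho|\le1$. For small $\eta$ this contradicts (3.6). $\square$

## 4. Almost maximal diameter, and strictness

Assume (1.1) and $d(p,q)\ge2r_0-\delta$, with $\delta>0$ small. In this section, constants depend only on $n$ and on their subscripts.

Following a device used in [11], we allow $|\nabla\rho|$ to exceed $1$ slightly on a fixed region. Let $I=[r_0/3,\,2r_0/3]$. Let $\Theta$ be the continuous function with $\Theta(r)=r$ for $r\le r_0/3$ and $\Theta(r)=r+3\delta$ for $r\ge2r_0/3-3\delta$, affine in between. Choose $\eta\le\epsilon\le\delta$ so that Proposition 3.2 applies, and put
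$$\rho=\min\{\Theta(d_p-\epsilon+\eta),\ 2r_0-\eta\}.$$
This function is admissible. Using Corollary 3.3 for the first inequality, we have
$$|\rho-d_p|\le3\delta,\qquad|\nabla\rho|\le1+C\delta\,\mathbf 1_{\{\rho\in I\}},\qquad|\nabla\rho-\nabla d_p|\le C\delta\ \text{ on }\{\rho<r_0\}.\tag{4.1}$$

By (3.6), $\int Q<C\delta\int_{\{\rho\in I\}}|v|^2$. In particular the last integral is positive, and we multiply $u$ by a positive constant to make it equal to $1$. For each open interval $K$ with $I\subset K\Subset(0,r_0)$, it follows that
$$\int_{\{\rho\in K\}}\big(|E|^2+|D|^2+|W|^2\big)\le C_K\delta.\tag{4.2}$$

On $(0,r_0)$ put $A(r)=\sin^{2n-1}r\cos r$ and $a=x-R/4$. Let $\gamma>0$ solve $\gamma'=a\gamma$, normalized by $\int_I\gamma^2A\,dr=1$. Since $2x=k+a$ and $A'/A=k+2(n-1)c$, we have
$$(\gamma^2A)'=(h+a)\gamma^2A.\tag{4.3}$$
Define $w=|v|/\gamma(\rho)$ on $\{\rho<r_0\}$. Below, $\|\cdot\|_K$ denotes total variation on $K$.

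**Lemma 4.1.** *For $\delta$ sufficiently small in terms of $n$ and $K$,*
$$\int_{\{\rho\in K\}}|\nabla w|^2\le C_K\delta,\qquad\big\|\rho_*(w^2\,dV)-A\,dr\big\|_K\le C_K\sqrt\delta .$$

*Proof.* We have $\nabla|v|=S\nu=(E+D)\nu+av$. Hence $\gamma\nabla w=(E+D)\nu-aW$, and the first estimate follows from (4.2).

For the second, consider the measures $\sigma=\rho_*(|v|^2dV)$ and $m=\rho_*(|v|\langle v,\nabla\rho\rangle dV)$ on $K$. Put $X=\sigma(K)$. Then
$$m-\sigma=\rho_*(\langle v,W\rangle dV),$$
and, in the sense of distributions,
$$m'=\rho_*\big(\operatorname{div}(|v|v)\,dV\big)=(h+a)\sigma+\rho_*\big(|v|\,(E+D)(\nu,\nu)\,dV\big).$$
By (4.2) and Cauchy–Schwarz, both $m-\sigma$ and $m'-(h+a)m$ have total variation at most $C_K\sqrt{\delta X}$.

By (4.3), $m/(\gamma^2A)$ is therefore a function whose oscillation is at most $C_K\sqrt{\delta X}$. So for some constant $b$,
$$\|\sigma-b\,\gamma^2A\,dr\|_K\le C_K\sqrt{\delta X}.$$
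Evaluating on $I$ gives $|b-1|\le C_K\sqrt{\delta X}$. Evaluating on $K$ then gives $X\le C_K(1+\sqrt{\delta X})$, so $X\le C_K$. Thus $\|\sigma-\gamma^2A\,dr\|_K\le C_K\sqrt\delta$. Dividing by $\gamma^2$ finishes the proof. $\square$

Given $F\in C_c^1(0,r_0)$, let $\Phi=F(\rho)\,w$, extended by zero. For small $\delta$, this is a Lipschitz function on $M$ with support in $B_{r_0-\delta}(p)$. Lemma 4.1 and (4.1) give
$$\big\|\nabla\Phi-F'(\rho)\,w\,\nabla d_p\big\|_{L^2}\le C_F\sqrt\delta,\tag{4.4}$$
$$\Big|\int_M\Phi^2-\int_0^{r_0}F^2A\Big|+\Big|\int_M|\nabla\Phi|^2-\int_0^{r_0}(F')^2A\Big|\le C_F\sqrt\delta.\tag{4.5}$$

The function $F_0$ satisfies $(AF_0')'=-4(n+1)AF_0$ and $F_0(r_0)=0$. Since $A=O(r^3)$ at the origin, cutting off at both ends gives functions $F_i\in C^1_c(0,r_0)$ with $F_i=F_0$ on $[1/i,\,r_0-1/i]$ and $F_i\to F_0$ in $W^{1,2}(A\,dr)$. In particular,
$$\frac{\int(F_i')^2A}{\int F_i^2A}\longrightarrow4(n+1).\tag{4.6}$$

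**Proof of Theorem C.** We use two disjoint balls, as in Cheng's argument [6]. Fix $i$ so that the quotient in (4.6) is below $4(n+1)+\varepsilon/2$. By (4.5), for $\delta\le\delta(n,\varepsilon)$ the corresponding $\Phi$ has Rayleigh quotient at most $4(n+1)+\varepsilon$.

Exchanging $p$ and $q$ gives a second such function, and the two supports are disjoint. A nonzero linear combination has mean zero, so $\lambda_1\le4(n+1)+\varepsilon$. The lower bound is the known estimate recalled in the introduction. $\square$

**Proof of Theorem A.** By Corollary 3.3, it remains to exclude $d(p,q)=2r_0$. In that case the construction above is available for every small $\delta$. By (4.5) and (4.6), the disjoint open balls $B_p=B_{r_0}(p)$ and $B_q=B_{r_0}(q)$ have first Dirichlet eigenvalues at most $4(n+1)$.

Let $f_p,f_q$ be their positive first Dirichlet eigenfunctions, extended by zero and scaled so that $f=f_p-f_q$ has mean zero. Since $\lambda_1\ge4(n+1)$, both Dirichlet eigenvalues equal $4(n+1)$, and $f$ is a first eigenfunction of $M$. In particular, $f$ is smooth.

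Construct $\Phi_i$ from $F_i$, taking $\delta_i\to0$ so quickly that $C_{F_i}\sqrt{\delta_i}\to0$. Then $(\Phi_i)$ is a minimizing sequence for the Dirichlet Rayleigh quotient of $B_p$, and its $L^2$ norms have a positive limit. The first Dirichlet eigenvalue of the connected set $B_p$ is simple. So a subsequence converges in $W^{1,2}$ to a nonzero multiple of $f_p$.

On each compact subset of $B_p\setminus\{p\}$, (4.1) and (4.4) give
$$\nabla\Phi_i-\frac{F_0'}{F_0}(d_p)\,\Phi_i\,\nabla d_p\longrightarrow0\quad\text{in }L^2 .$$
Hence $f/F_0(d_p)$ has zero gradient on the connected set $B_p\setminus\{p\}$. The same argument applies at $q$. We obtain constants $c_p,c_q>0$ with
$$f=c_pF_0(d_p)\ \text{ on }B_p,\qquad f=-c_qF_0(d_q)\ \text{ on }B_q .$$

Along a unit-speed minimizing geodesic from $p$ to $q$, the smooth function $f$ therefore equals $c_pF_0(r)$ for $r<r_0$ and $-c_qF_0(2r_0-r)$ for $r>r_0$. Matching second derivatives at $r_0$ gives $(c_p+c_q)F_0''(r_0)=0$. But $F_0''(r_0)=2(n-1)\neq0$, a contradiction. $\square$

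## 5. Optimality: proof of Theorem B

The notation of Sections 2–4 is no longer in force, except for $r_0$. We construct metrics on $\mathbb{CP}^n$ with $\operatorname{Ric}\ge g$ and $\liminf\operatorname{diam}\ge L_n$. Rescaling and applying Theorem A then gives Theorem B.

We use two published results.

* **Twisted Kähler–Einstein metrics.** Let $0<\beta<1$, and let $\theta\in2\pi(1-\beta)c_1(\mathbb{CP}^n)$ be a Kähler form. There is a unique Kähler form $\omega\in2\pi\beta c_1(\mathbb{CP}^n)$ with $\operatorname{Ric}(\omega)=\omega+\theta$. Existence follows from [17, Theorem 1], since $\mathbb{CP}^n$ is Kähler–Einstein. For uniqueness see [1, 3].
* **The segment inequality** [5, Theorem 2.11]. On a closed manifold with $\operatorname{Ric}\ge0$ and normalized volume measure $\mu$, every continuous $H\ge0$ satisfies
$$\iint\Big(\int_{\gamma_{pq}}H\Big)\,d\mu(p)\,d\mu(q)\le C(\dim M)\operatorname{diam}(M)\int H\,d\mu .$$
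Here $\gamma_{pq}$ is the minimizing geodesic, which is unique for almost every pair.

### The metrics

On $(\mathbb C^*)^n\subset\mathbb{CP}^n$ put $x_i=\log|z_i|^2$. Let
$$P=\Big\{Y\in\mathbb R^n:\ Y_i>-1,\ \sum Y_i<1\Big\},\qquad\xi=e_1-e_2,$$
$$\Lambda=2\overline P\cap\mathbb Z^n,\qquad\Lambda_0=\Lambda\cap\xi^\perp .$$
For small $\beta>0$ define
$$\psi(x)=\frac{1-\beta}2\log\Big(\sum_{\alpha\in\Lambda_0}e^{\langle\alpha,x\rangle}+e^{-1/\beta^2}\sum_{\alpha\in\Lambda\setminus\Lambda_0}e^{\langle\alpha,x\rangle}\Big).$$
The set $\Lambda$ indexes the homogeneous monomials of degree $2n+2$. So $\theta=i\partial\bar\partial\psi$ is a multiple of the pullback of a Fubini–Study form under the Veronese embedding. It is a Kähler form in $2\pi(1-\beta)c_1(\mathbb{CP}^n)$.

Let $\omega=\omega_\beta$ solve $\operatorname{Ric}(\omega)=\omega+\theta$. Then $\operatorname{Ric}\ge g$, and the volume is a constant multiple of $\beta^n$.

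By uniqueness, $\omega$ is invariant under the compact torus and under $z_1\leftrightarrow z_2$. Thus $\omega=i\partial\bar\partial\varphi(x)$, where $\varphi-\beta\varphi_{FS}$ extends to a smooth invariant function on $\mathbb{CP}^n$ and
$$\varphi_{FS}=(n+1)\log\Big(1+\sum e^{x_i}\Big)-\sum x_i .$$
Normalize $\varphi(0)=0$. The function $\varphi$ is strictly convex. The rescaled moment map $Y=\beta^{-1}D\varphi$ is a diffeomorphism $\mathbb R^n\to P$, and it extends smoothly to $\mathbb{CP}^n$.

The function $\log\det D^2\varphi+\varphi+\psi$ also extends smoothly. It is pluriharmonic by the equation for $\omega$, hence constant. So the normalized volume $\mu$ has two descriptions:

* in the variable $x$, it is proportional to $e^{-\varphi-\psi}dx$;
* in the variable $Y$, it is normalized Lebesgue measure on $P$, independently of $\beta$.

Write $x=(t/\beta)\xi+x'$ with $t\in\mathbb R$ and $x'\in\xi^\perp$. Put
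$$s=\langle Y,\xi\rangle=\varphi_t,\qquad\tau=\varphi_{tt}.$$
For torus-invariant functions, $|\nabla G|^2=2\varphi^{ij}G_{x_i}G_{x_j}$. Therefore
$$|\nabla s|^2=2\tau.\tag{5.1}$$

Let $b=n+1$. The slice $P\cap\{Y_1-Y_2=s\}$ is an $(n-1)$-simplex of size proportional to $b-|s|$. So for every $\beta$, the distribution of $s$ has density
$$m(s)=\frac n{2b^n}(b-|s|)^{n-1},\qquad|s|<b .$$
Define
$$a(s)=\frac1{m(s)}\int_{|s|}^b\sigma\,m(\sigma)\,d\sigma=\frac{b\,(b-|s|)}n-\frac{(b-|s|)^2}{n+1}.$$
Then $(ma)'=-sm$, and hence $\int am=\int s^2m$.

The substitution $b-|s|=(b^2/n)\sin^2r$, with $0<r\le r_0$, gives $a=(b^3/n^2)\sin^2r\cos^2r$. Consequently,
$$\int_{-b}^b\frac{ds}{\sqrt{2a(s)}}=2\sqrt{2b}\;r_0=L_n.\tag{5.2}$$
We will show that $\tau-a(s)\to0$ in $L^1(\mu)$ along a sequence $\beta\to0$.

### Step 1: the limit of the potentials

Use the coordinates $(t,x')$. We have $|\varphi_t|\le b$ and $|D_{x'}\varphi|\le C\beta$. Along a sequence $\beta\to0$, therefore, $\varphi$ converges locally uniformly to an even convex function $f(t)$ with $f(0)=0$. Also
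$$\psi\longrightarrow\psi_0(x')=\tfrac12\log\sum_{\alpha\in\Lambda_0}e^{\langle\alpha,x'\rangle}$$
locally uniformly.

The set $\Lambda_0$ contains $\pm(e_1+e_2)$ and $\pm e_i$ for $i\ge3$. So $\psi$ and $\psi_0$ are bounded below by a fixed positive multiple of $|x'|$. For small $\beta$ the same holds for $V(0,x')$, where $V=\varphi+\psi$.

Both $\varphi$ and $\psi$ are even and convex in $t$, so $\varphi_t$ and $\psi_t$ have the same sign. With $Z_\beta=\int e^{-V}dt\,dx'$, integration in $t$ gives
$$\int|s|\,m\,ds+\int|\psi_t|\,d\mu=\int|V_t|\,d\mu=\frac2{Z_\beta}\int e^{-V(0,x')}dx'.\tag{5.3}$$
Thus $Z_\beta$ is bounded. By Fatou's lemma $Z_0:=\int e^{-f}dt$ is finite, so $f$ grows linearly.

The convex functions $V$ now converge to the coercive function $f+\psi_0$. Hence $V\ge c(|t|+|x'|)-C$ with $c>0$, uniformly for small $\beta$ in the sequence. This bound justifies the uses of dominated convergence below.

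By convexity, $\varphi_t\to f'(t)$ almost everywhere. So $f'$ pushes $Z_0^{-1}e^{-f}dt$ forward to $m\,ds$. The right side of (5.3) converges to
$$\frac2{Z_0}=\frac1{Z_0}\int|f'|e^{-f}dt=\int|s|\,m\,ds .$$
It follows that
$$\int|\psi_t|\,d\mu\longrightarrow0.\tag{5.4}$$

Since $f'$ is monotone and $m\,ds$ has no atoms, the pushforward relation says
$$\int_{-b}^{f'(t)}m=\frac1{Z_0}\int_{-\infty}^te^{-f}.$$
Hence $f':\mathbb R\to(-b,b)$ is a $C^1$ diffeomorphism. Its inverse $T$ satisfies $m/T'=Z_0^{-1}e^{-f(T)}$. The right side has derivative $-sm$ and tends to zero at $\pm b$. Therefore
$$T'=1/a.\tag{5.5}$$
Dominated convergence in $(t,x')$ also gives
$$\int_{\{|s|\le b'\}}|t-T(s)|\,d\mu\longrightarrow0\qquad\text{for every }b'<b.\tag{5.6}$$

### Step 2: convergence of the gradient

Integration by parts in $t$ and (5.4) give
$$\int\tau\,d\mu=\int\varphi_t(\varphi_t+\psi_t)\,d\mu=\int s^2m\,ds+o(1)=\int a(s)\,d\mu+o(1).\tag{5.7}$$

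Now regard $t$ as a function of $Y\in P$, and let $\partial_e$ be the derivative in the direction $e=\xi/2$. Then $\partial_es=1$. Since $t=\beta\langle x,e\rangle$,
$$\partial_et=\beta^2(D_x^2\varphi)^{-1}(e,e),\qquad\tau=\beta^{-2}D_x^2\varphi(\xi,\xi).$$
By Cauchy–Schwarz, $\tau\,\partial_et\ge\langle\xi,e\rangle^2=1$.

Fix $\zeta\in C_c^\infty(P)$ with $0\le\zeta\le1$. The function $\zeta a(s)^2$ is Lipschitz with compact support in $P$. Integrating by parts in $Y$ and using (5.6) and (5.5), we obtain
$$\begin{aligned}
\int\frac{\zeta a^2}\tau\,d\mu\le\int\zeta a^2\,\partial_et\,d\mu
&=-\int\partial_e(\zeta a^2)\,t\,d\mu\\
&=-\int\partial_e(\zeta a^2)\,T(s)\,d\mu+o(1)\\
&=\int\zeta a\,d\mu+o(1).
\end{aligned}$$
Together with (5.7), this yields
$$\int\zeta\,\frac{(\tau-a)^2}\tau\,d\mu\le\varepsilon_\zeta+o(1),\qquad\varepsilon_\zeta:=\int(1-\zeta)a\,d\mu .$$
The number $\varepsilon_\zeta$ is independent of $\beta$, and it can be made arbitrarily small by the choice of $\zeta$.

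We have $(a-\tau)_+\le(1-\zeta)a+\zeta|\tau-a|$. So Cauchy–Schwarz and (5.7) give
$$\limsup\int(a-\tau)_+\,d\mu\le\varepsilon_\zeta+C\sqrt{\varepsilon_\zeta}.$$
Hence $\int(a-\tau)_+d\mu\to0$. Using (5.7) once more,
$$\int|\tau-a(s)|\,d\mu\longrightarrow0.\tag{5.8}$$

### Step 3: the diameter

Fix $0<b'<b$ and $\chi\in C_c^\infty(-b',b')$ with $0\le\chi\le1$. Let $G$ be a primitive of $\chi/\sqrt{2a}$. Then $G(s)$ is a $C^1$ function on $\mathbb{CP}^n$, and by (5.1),
$$|\nabla G(s)|=\chi\sqrt{\tau/a}\le1+C_\chi|\tau-a| .$$
The sets $U_\pm=\{\pm s>b'\}$ have positive $\mu$-measure, independent of $\beta$. For $p\in U_-$ and $q\in U_+$,
$$\int_{-b}^b\frac{\chi\,ds}{\sqrt{2a}}=G(s(q))-G(s(p))\le\operatorname{diam}(\mathbb{CP}^n,\omega_\beta)+C_\chi\int_{\gamma_{pq}}|\tau-a| .$$

Average this inequality over $U_-\times U_+$. The diameters are bounded by Myers' theorem, so the segment inequality and (5.8) show that the average of the last term tends to zero. Finally let $b'\to b$ and $\chi\uparrow1$. By (5.2),
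$$\liminf\operatorname{diam}(\mathbb{CP}^n,\omega_\beta)\ge L_n$$
along our sequence. This proves Theorem B. $\square$
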